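\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmBp}{Theorem B$'$}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}
\title{Concordance of knots without a dual sphere}
\author{Claude}
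\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly when the concordance lightbulb theorem holds. Let $x$ be a free homotopy class of loops in a closed, oriented $3$-manifold other than $S^3$. If some knot in $x$ crosses an embedded sphere exactly once, then all knots in $x$ are known to be smoothly concordant. We show that in every other case $x$ contains infinitely many topological concordance classes, even modulo local knotting. This proves the almost-concordance conjecture of Levine, Celoria and Friedl--Nagel--Orson--Powell. Moreover, each of these topological concordance classes contains infinitely many knots which are distinct in smooth concordance modulo local knotting. We also settle two cases left open by Davis--Nagel--Park--Ray in $S^1\times S^2$: there are winding number three knots which are not topologically slice in $D^2\times S^2$, and for every odd winding number other than $\pm1$ there are knots which are topologically but not smoothly slice.
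\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed, connected, oriented $3$-manifold. By a knot in $Y$ we mean an oriented, smoothly embedded circle. Two knots are \emph{smoothly (resp.\ topologically) concordant} when they form the two ends of a smooth (resp.\ locally flat) annulus in $Y\times I$. Such knots are freely homotopic, so concordance is studied one class $x\in[S^1,Y]$ at a time. Davis--Nagel--Park--Ray~\cite[Theorem A]{DNPR} and Yildiz~\cite{Yil} proved the \emph{concordance lightbulb theorem}: all knots homotopic to $S^1\times\{pt\}$ in $S^1\times S^2$ are smoothly concordant. The topological version is due to Friedl--Nagel--Orson--Powell~\cite{FNOP}. We say that $x$ \emph{has a dual sphere} if some knot in $x$ meets an embedded $2$-sphere transversely in a single point. The lightbulb theorem is known to hold for every such class (see Proposition~\ref{prop:lightbulb}). In this paper we show that it holds for no other.

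We do so without making use of the supply of knots in $S^3$. Following~\cite{Cel}, two knots $K,K'\subset Y$ are \emph{almost concordant}, in either category, if $K\#J$ is concordant to $K'$ for some knot $J\subset S^3$. All knots in $S^3$ are almost concordant, so this manifold has to be excluded.

\begin{thmA}[Converse of the concordance lightbulb theorem]
Let $Y\neq S^3$, and let $x\in[S^1,Y]$ be a class with no dual sphere. Then $x$ contains an infinite family of knots which are pairwise distinct in topological almost concordance.
\end{thmA}

This is the \emph{almost-concordance conjecture} of A.~Levine, Celoria~\cite{Cel} and Friedl--Nagel--Orson--Powell~\cite{FNOP}, in the form stated by Stees~\cite{Ste}. It was known for null-homotopic classes~\cite{Sch,FNOP,Yil}, for Seifert fibers~\cite{Mil}, for lens spaces~\cite{NOPP}, and for null-homologous classes in $\#^kS^1\times S^2$~\cite{Kuz}. Further cases appear in~\cite{FNOP}, among them torsion classes which do not normally generate, and classes which are twice a primitive homology class of infinite order. Most recently, Stees~\cite{Ste} verified the conjecture for a large family of classes in aspherical manifolds. He also records as open the weaker \emph{concordance conjecture}, that a class with no dual sphere contains infinitely many concordance classes. For $S^1\times S^2$, that statement follows from~\cite[Theorem B]{DNPR}.

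The same construction separates the two categories, and it does so in every concordance class.

\begin{thmAp}
Let $Y\neq S^3$, and let $x\in[S^1,Y]$ be a class with no dual sphere. Then every knot in $x$ is topologically concordant to infinitely many knots which are pairwise distinct in smooth almost concordance.
\end{thmAp}

Nagel--Orson--Park--Powell~\cite{NOPP} found an infinite family of this kind in the trivial class, and a pair of such knots in each class in a lens space. They posed the problem of finding infinite families in essential classes, which Theorem~A$'$ solves. Combining our results with the lightbulb theorem gives a dichotomy.

\begin{corollary}
For $Y\neq S^3$ and $x\in[S^1,Y]$, the following are equivalent.
\begin{enumerate}
\item The class $x$ has a dual sphere.
\item All knots in $x$ are smoothly concordant.
\item There are only finitely many topological almost concordance classes in $x$.
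\item Some topological concordance class in $x$ meets only finitely many smooth almost concordance classes.
\end{enumerate}
\end{corollary}

Finally we return to $S^1\times S^2$. The \emph{winding number} of a knot is its class in $H_1(S^1\times S^2)=\Z$, and the knot is \emph{smoothly (resp.\ topologically) slice} if it bounds a smooth (resp.\ locally flat) disk in $D^2\times S^2$. In~\cite[Theorems C and C$'$]{DNPR}, knots which are not topologically slice are constructed for winding numbers $w\neq\pm1,\pm3$, and knots which are topologically but not smoothly slice for even $w$. The remaining cases are left open there, and we settle them.

\begin{thmB}
For $w=\pm3$, there are infinitely many knots in $S^1\times S^2$ of winding number $w$ which are not topologically slice and are pairwise distinct in topological almost concordance.
\end{thmB}

\begin{thmBp}
For every odd $w\neq\pm1$, there are infinitely many knots in $S^1\times S^2$ of winding number $w$ which are topologically slice and topologically concordant to each other, but are not smoothly slice and are pairwise distinct in smooth concordance.
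\end{thmBp}

Thus Theorems C and C$'$ of~\cite{DNPR} hold for all $w\neq\pm1$. By the lightbulb theorem, this range is optimal.

\subsection*{Outline}
Section~\ref{sec:prelims} recalls the lightbulb theorem and two ways of modifying a knot. In Section~\ref{sec:covers} we show that a knot whose class has no dual sphere lifts, in some finite cover of $Y$, to a link whose components are homologically dependent mod $p$. This is the only place where the absence of a dual sphere is used. The dependence yields a branched cover $M_1$, and a further finite cover of $Y$ induces an unbranched cover $M_2\to M_1$. Local knots affect $M_1$ and $M_2$ in proportion to the degree of this cover. In Section~\ref{sec:branched} we construct a curve whose lifts are algebraically unlinked in $M_1$ but not in $M_2$, so that modifications along it do not act proportionally. We detect this with signatures in Section~\ref{sec:top}, proving Theorem~A, and with correction terms in Section~\ref{sec:smooth}, proving Theorem~A$'$. Section~\ref{sec:slice} contains the proofs of Theorems~B and~B$'$.

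Covering links were applied to these problems in~\cite{FNOP,NOPP,DNPR}, and correction terms of branched covers were introduced as concordance invariants in~\cite{MO}. The sources of the other ideas that we use are indicated where they occur.

\section{Preliminaries}\label{sec:prelims}

We write $E_K$ for the exterior of a knot $K$. For $J\subset S^3$, we write $nJ$ for the connected sum of $n$ copies and $\Sigma_p(J)$ for the $p$-fold cyclic branched cover. Covers are connected unless stated otherwise. Locally flat surfaces in $4$-manifolds have normal bundles~\cite[Section 9.3]{FQ}, which we use without comment. A framed, oriented link with null-homologous components in a closed, oriented $3$-manifold has a well-defined integral \emph{linking matrix}, with the framings on the diagonal. The signature of a $4$-manifold $W$ is denoted by $\sigma(W)$.

The following form of the lightbulb theorem is stated in~\cite{Ste}, where it is credited to~\cite{DNPR,Yil,FNOP}. For completeness we include a proof, which is Norman's trick~\cite{Nor}.

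\begin{proposition}\label{prop:lightbulb}
If $x$ has a dual sphere, then all knots in $x$ are smoothly concordant.
\end{proposition}

\begin{proof}
Let $K_0$ be a knot in $x$ meeting a sphere $S$ transversely once, and let $K$ be any knot in $x$. Take a generic homotopy from $K_0$ to $K$ which is stationary on $[0,\frac12]$. Its trace is an immersed annulus in $Y\times I$, with transverse double points $q_1,\dots,q_n$. For distinct $t_i\in(0,\frac12)$, the spheres $S\times\{t_i\}$ are disjoint, and each meets the annulus in one point $r_i$. Choose disjoint arcs on the annulus from $q_i$ to $r_i$, avoiding the other double points. The $i$th arc leaves $q_i$ along one sheet. Tube the other sheet into $S\times\{t_i\}$, using the normal circle bundle of the annulus over the arc. The result is an embedded annulus.
\end{proof}

\subsection{Twisting and infection}
Let $L$ be a framed link in a closed, oriented $3$-manifold $M$, and let $J\subset S^3$ be a knot. The \emph{infection} $M(L;J)$ is obtained by replacing a tubular neighborhood of each component $c$ of $L$ with a copy of $E_J$. The meridian $\mu_J$ is glued to the framing longitude of $c$, and the Seifert longitude $\lambda_J$ is glued to the meridian $\mu_c$. If $J$ is the unknot, then $M(L;J)=M$.

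Suppose that $K\subset Y$ is a knot and that $\eta\subset E_K$ bounds an embedded disk in $Y$. Frame $\eta$ by the disk, and let $B$ be a ball neighborhood of the disk. Both $(-1)$-surgery and infection along $\eta$ turn $B$ into a ball again. So the resulting manifolds are identified with $Y$, by the identity outside $B$. We denote the images of $K$ by $K(\eta)$ and $K(\eta;J)$ respectively. The first has a full twist in the strands passing through the disk, and in the second these strands are tied in parallel into $J$. Both knots are homotopic to $K$. If $J$ is topologically slice, then running the strands in parallel along a concordance from $J$ to the unknot gives a topological concordance from $K(\eta;J)$ to $K$, which is a product outside $B\times I$.

We also record a standard fact about surgery.

\begin{lemma}\label{lem:torus}
Let $M=A\cup_TA'$ be split along a torus $T$, and let $\beta\subset T$ be an essential simple closed curve. Surgery on $\beta$, with the framing induced by $T$, yields the connected sum of the Dehn fillings of $A$ and $A'$ along $\beta$.
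\end{lemma}

\begin{proof}
Two meridian disks cut the surgery solid torus into two $2$-handles, attached along $\beta$ to $A$ and to $A'$. This produces the two Dehn fillings with a ball removed from each, glued along their boundaries.
\end{proof}

\section{Dual spheres and finite covers}\label{sec:covers}

The goal of this section is the following.

\begin{proposition}\label{prop:dependent}
Let $p$ be a prime and suppose that $x$ has no dual sphere. Then there is a finite regular cover $Y_1\to Y$ such that, for every knot $K$ in $x$, the components of the preimage of $K$ are linearly dependent in $H_1(Y_1;\F_p)$.
\end{proposition}

This is related to the fact that finite quotients detect primitive elements of free and virtually free groups~\cite{PP,GJZ}. Our argument follows the tradition of Whitehead's cut vertex lemma~\cite{Sta}. The strategy of removing cut vertices and then solving gluing equations is modeled on Wilton's work on free groups~\cite{Wil}. Working over a finite field makes the gluing equations easy to solve.

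We use two consequences of geometrization and the work of Agol and Wise. Let $\pi$ be the fundamental group of a compact $3$-manifold. First, $\pi$ is residually finite~\cite{Hem}. Second, $\pi$ is good in the sense of Serre (\cite{Cav}, \cite[(H.26)]{AFW}); in particular, every class in $H^2(\pi;\F_p)$ vanishes on some subgroup of finite index.

\subsection{Whitehead graphs}
A \emph{splitting system} is a finite, possibly empty, union $\cS\subset Y$ of disjoint embedded spheres such that each component of $Y$ cut along $\cS$ is a closed irreducible manifold with finitely many open balls removed. We call these components \emph{pieces}, and we count $S^3$ as irreducible. Splitting systems exist by the prime decomposition theorem.

Consider all transverse pairs $(K,\cS)$, where $K$ is a knot in $x$ and $\cS$ is a splitting system. Choose one which minimizes $|K\cap\cS|$ and, subject to this, maximizes the number of spheres of $\cS$ which meet $K$. The latter number is at most $|K\cap\cS|$, so this is possible. Until the end of the proof of Lemma~\ref{lem:gluing}, assume that $K\cap\cS\neq\emptyset$.

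For a piece $P$, let $\Gamma(P)$ be the graph with a vertex for each boundary sphere of $P$ and an edge for each arc of $K$ in $P$. Since spheres are simply connected, a closed edge path determines a conjugacy class in $\pi_1(P)$. By residual finiteness, there is a finite regular cover $\widehat P\to P$ in which no embedded cycle of $\Gamma(P)$ that is essential in $P$ has a closed lift. Define $\Gamma(\widehat P)$ in the same way, using the lifted arcs. The deck group $Q_P$ acts freely on its vertices and edges, with quotient $\Gamma(P)$. Recall that a \emph{cut vertex} of a graph is a vertex whose removal disconnects the component containing it.

\begin{lemma}\label{lem:cut}
The graph $\Gamma(\widehat P)$ has no loop edges and no cut vertices.
\end{lemma}

\begin{proof}
A loop edge would project to a loop edge of $\Gamma(P)$ which is inessential in $P$. The corresponding arc of $K$ could be homotoped across $\cS$, reducing $|K\cap\cS|$ by two. So there are no loop edges.

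Suppose that there is a cut vertex. The \emph{blocks} of a graph are its maximal connected subgraphs without a cut vertex of their own. Since $\Gamma(\widehat P)$ is finite, some block $C$ contains exactly one cut vertex $u$ of $\Gamma(\widehat P)$. The graph $C-u$ is nonempty and connected, each of its vertices lies in no block other than $C$, and some edge at $u$ is not in $C$.

If $q\in Q_P$ sends a vertex of $C-u$ into $C$, then $qC=C$. Hence $qu=u$, and so $q=1$. Every edge of $C$ has an endpoint in $C-u$, so it follows that $C$ projects isomorphically onto a subgraph $\overline C\subset\Gamma(P)$. Let $S$ be the boundary sphere of $P$ below $u$. We obtain three properties.
\begin{enumerate}
\item Every embedded cycle in $\overline C$ has a closed lift, and so is inessential in $P$.
\item Every edge at a vertex of $\overline C-S$ belongs to $\overline C$.
\item Some edge at $S$ belongs to $\overline C$, and some edge at $S$ does not.
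\end{enumerate}

Choose a spanning tree of $\overline C-S$, together with one edge of $\overline C$ joining it to $S$. Choose also a disk $D_0\subset S$ which contains those points of $K\cap S$ that are endpoints of arcs of $\overline C$, and no others. Let $R$ be a regular neighborhood in $P$ of the union of $D_0$, the chosen arcs, and the spheres of $\overline C-S$. The frontier of $R$ consists of a disk and some spheres tubed together along a tree. It is therefore a properly embedded disk $D_1\subset P$, with boundary parallel to $\partial D_0$.

By (2), the arcs of $K$ which are not in $\overline C$ miss $R$. By (1), each arc in $\overline C$ is homotopic into $R$ relative to its endpoints. So after a homotopy of $K$ which does not change $K\cap\cS$, we may assume that $K$ is an embedded knot disjoint from $D_1$. Compress $S$ along $D_1$. This replaces $S$ with two spheres, both of which meet $K$ by (3), and it leaves $|K\cap\cS|$ unchanged.

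The new collection is again a splitting system. Indeed, push the two new spheres into the interior of $P$, so that together with $S$ they bound a thrice punctured $3$-sphere. Adding spheres to a splitting system gives a splitting system. Deleting $S$ afterwards glues the thrice punctured $3$-sphere to a neighboring piece, which only adds a puncture to that piece. We have contradicted the choice of $(K,\cS)$.
\end{proof}

\subsection{Assembling a cover}

\begin{lemma}\label{lem:gluing}
There are a finite cover $Y'\to Y$ and a nontrivial formal $\F_p$-linear combination $z$ of the components of the preimage of $K$, such that $z$ has intersection number $0\in\F_p$ with every lift of a sphere of $\cS$.
\end{lemma}

\begin{proof}
Orient each sphere $S$ of $\cS$, let $\epsilon(y)$ denote the sign of $y\in K\cap S$, and set
\[
V_S=\Big\{a\colon K\cap S\to\F_p\ \Big|\ \sum_y\epsilon(y)a(y)=0\Big\}.
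\]
For a piece $P$, let $Z_P$ be the space of $\F_p$-valued $1$-cycles in $\Gamma(\widehat P)$, with edges oriented by $K$. We view its elements as labelings of the arcs in $\widehat P$. Each boundary sphere $u$ of $\widehat P$ maps homeomorphically to a sphere $S$ of $\cS$, and restricting labels to $u$ gives a linear map $Z_P\to V_S$.

This map is onto. By Lemma~\ref{lem:cut}, any two edges at $u$ have their other endpoints joined by a path avoiding $u$, and so they lie on a common embedded cycle. Hence the image contains every element of $V_S$ supported on two points, and such elements span $V_S$.

Let $d$ be a common multiple of the numbers $|Q_P||Z_P|$. For each piece $P$ and each $\zeta\in Z_P$, take $d/(|Q_P||Z_P|)$ copies of $\widehat P$ labeled by $\zeta$. Over each side of each sphere $S$ we now have $d$ boundary spheres. By the surjectivity above, each $a\in V_S$ appears on exactly $d/|V_S|$ of them. We can therefore glue the spheres over one side of $S$ to those over the other side so that the labels match. The result is a $d$-fold cover of $Y$, possibly disconnected, in which the label is constant along each component of the preimage of $K$. By the definition of $V_S$, the resulting cycle has intersection number zero with each lifted sphere.

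Some sphere $S$ meets $K$. It does so in at least two points, because $x$ has no dual sphere. Thus $V_S\neq0$, and some label is nonzero. Let $Y'$ be a component of the cover containing a nonzero label.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dependent}]
Homotopies lift to covers, so it is enough to treat the knot $K$ chosen above. Take $Y'$ and $z$ from Lemma~\ref{lem:gluing} if $K$ meets $\cS$, and take $Y'=Y$ and $z=K$ otherwise.

Let $\widetilde Y$ be the universal cover. By the sphere theorem, the universal cover of an irreducible manifold has trivial second homology. Hence the second homology of the universal cover of each piece is generated by its boundary spheres. By the Mayer--Vietoris sequence, $\pi_2(Y')=H_2(\widetilde Y)$ is generated by lifts of spheres of $\cS$. So the Poincar\'e dual of $z$ vanishes on $\pi_2(Y')$. The exact sequence
\[
0\to H^2(\pi_1(Y');\F_p)\to H^2(Y';\F_p)\to\operatorname{Hom}(\pi_2(Y'),\F_p)
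\]
shows that it comes from $H^2(\pi_1(Y');\F_p)$. By goodness it pulls back to zero in a finite cover $Y_1\to Y'$, which we may take to be regular over $Y$. This pullback is Poincar\'e dual to the full preimage of $z$. That preimage is a nontrivial combination of components of the preimage of $K$, as required.
\end{proof}

\section{Branched covers}\label{sec:branched}

From now on $p$ is an odd prime.

\begin{definition}
Let $Y'\to Y$ be a finite cover and let $E'\subset Y'$ be the preimage of $E_K$. A \emph{branching character} for $K$ over $Y'$ is a homomorphism $\chi\colon H_1(E')\to\Z/p$ which is nonzero on the meridian of at least one component of the preimage of $K$. It determines a connected $p$-fold cyclic cover of $Y'$, branched along the components on whose meridians $\chi$ is nonzero.
\end{definition}

There are finitely many branching characters over a given $Y'$. Let $K'$ be the preimage of $K$, with components $K'_i$ and meridians $\mu_i$. By excision and duality, the cohomology sequence of $(Y',E')$ becomes
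\[
H^1(E';\F_p)\to H_1(K';\F_p)\to H_1(Y';\F_p),
\]
where the first map sends $\chi$ to $\sum\chi(\mu_i)[K'_i]$. So a branching character exists exactly when the $K_i'$ are linearly dependent mod $p$.

\begin{lemma}\label{lem:tower}
Suppose that $Y\neq S^3$ and that $x$ has no dual sphere. Then there are an odd prime $p$ and finite covers $Y_2\to Y_1\to Y$, both regular over $Y$, such that
\begin{enumerate}
\item every knot in $x$ has a branching character over $Y_1$, and
\item some element $h_0$ of the kernel of $\pi_1(Y_1)\to H_1(Y_1;\F_p)$ does not lie in $\pi_1(Y_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\pi_1(Y)$ is infinite, take any odd $p$, and take $Y_1$ from Proposition~\ref{prop:dependent}. The kernel in (2) has finite index, so it contains some $h_0\neq1$, and residual finiteness provides $Y_2$. If $\pi_1(Y)$ is finite, then it is nontrivial by the Poincar\'e conjecture. Take $p$ not dividing its order, $Y_1=Y$, and $Y_2$ the universal cover. Both conditions hold since $H_1(Y;\F_p)=0$.
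\end{proof}

Fix such data, and let $N$ be the degree of $Y_2\to Y_1$. A branching character $\chi$ over $Y_1$ pulls back to one over $Y_2$, because meridians lift to meridians. We denote the two branched covers by $M_1(K,\chi)$ and $M_2(K,\chi)$. There is an unbranched $N$-fold cover
\[
M_2(K,\chi)\to M_1(K,\chi).
\]

Fix also a spin structure on $Y$. It pulls back to the complement of the branch set in $M_i(K,\chi)$. It then extends over the branch set, because the bounding spin structure on a meridian pulls back to the bounding spin structure under a cover of odd degree. We call the result the \emph{preferred} spin structure. In the same way, a $p$-fold cover of a smooth spin $4$-manifold branched along a smooth surface is spin.

\subsection{Concordances and local knots}

\begin{lemma}\label{lem:concordance}
A topological concordance from $K$ to $K'$ induces a bijection $\chi\mapsto\chi'$ between their branching characters over $Y_1$, and rational homology cobordisms $W_i$ from $M_i(K,\chi)$ to $M_i(K',\chi')$. There is an $N$-fold cover $W_2\to W_1$ extending the given covers on the boundary. If the concordance is smooth, then the $W_i$ are smooth and the preferred spin structures extend over them.
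\end{lemma}

\begin{proof}
The preimage of the concordance in $Y_i\times I$ is a concordance of links. Let $X_i$ be its exterior and let $E_i$ be either end of $X_i$. The Mayer--Vietoris sequence gives $H_*(X_i,E_i;\Z)=0$. So $\chi$ extends uniquely over $X_1$, and we let $\chi'$ be its restriction to the other end. Meridians at the two ends of an annulus are homologous, so this gives a bijection of branching characters.

Let $W_i\to Y_i\times I$ be the associated branched cover. The module $\F_p[\Z/p]$ has a finite filtration whose quotients are trivial modules $\F_p$, and hence $H_*(X_i,E_i;\F_p[\Z/p])=0$. The rest of $W_i$ consists of thickened annuli, which are products. Thus $W_i$ is an $\F_p$-homology cobordism, and so a rational one. The remaining assertions follow from the construction.
\end{proof}

\begin{lemma}\label{lem:local}
For $J\subset S^3$, the branching characters of $K$ and $K\#J$ are in natural bijection. For each $\chi$ there is an integer $m$ such that
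\[
M_1(K\#J,\chi)=M_1(K,\chi)\,\#\,m\Sigma_p(J),\qquad M_2(K\#J,\chi)=M_2(K,\chi)\,\#\,mN\Sigma_p(J).
\]
The covering is trivial over the new summands, and the preferred spin structure restricts on each of them to the one pulled back from $S^3$.
\end{lemma}

\begin{proof}
Tie $J$ into $K$ inside a small ball. This does not change the first homology of the preimage of the exterior. Let $m$ be the number of lifts of the ball to $Y_1$ in which $\chi$ is nonzero on the meridian. Each of these is covered by a punctured copy of $\Sigma_p(J)$, and each other lift is covered by $p$ balls. Every lift of the ball to $Y_1$ has $N$ lifts to $Y_2$.
\end{proof}

\subsection{Curves with prescribed linking}
We next build the curves along which we will twist and infect. The construction is a variation on the classical realization of Alexander polynomials by surgery; compare also the modifications along Brunnian links in~\cite{Ste}.

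Let $K$ be a knot in any $Y$, let $G=\pi_1(E_K)$, and let $\mu\in G$ be a meridian. If $M\to Y$ is a finite cover, branched at most over $K$, then $G$ acts on the right on the fiber $\Omega$ over the basepoint. The \emph{matrix} of $\gamma\in\Z[G]$ has as its $(u,v)$ entry the coefficient of $v$ in $u\gamma\in\Z[\Omega]$.

\begin{proposition}\label{prop:curve}
For every $\alpha\in\Z[G]$ there is an oriented knot $\eta\subset E_K$ with the following properties.
\begin{enumerate}
\item It is null-homotopic in $E_K$, and bounds an embedded disk in $Y$ which meets $K$ algebraically zero times. The disk can be chosen to miss any given knot in $E_K$.
\item For every $M\to Y$ as above, the lifts of $\eta$ to $M$, with the lifts of the disk framing, have linking matrix $A+A^T$, where $A$ is the matrix of $(1-\mu)\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\alpha=\sum_{i=1}^r\epsilon_ig_i$ with $\epsilon_i=\pm1$ and $g_i\in G$. Choose a small ball $B$ meeting $K$ in an unknotted arc, such that the solid torus $V=B\cap E_K$ contains the basepoint and has core $\mu$. Let $a\cup b\subset V$ be the Bing double of the core. It is an unlink in $B$, and each of $a$ and $b$ bounds an embedded disk in $V$. We use the zero framings.

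The preimage of $a\cup b$ in the infinite cyclic cover of $V$ is a chain, in which the linking numbers of consecutive components are alternately $1$ and $-1$. So for suitable orientations and basing paths in $V$, the disk for $a$ meets $b$ in two points, which contribute $1$ and $-\mu$. The basing paths index the lifts of $a$ and $b$ to $M$ by $\Omega$. Lifting the disks, we find
\begin{equation}\label{eq:bing}
\lk(a_u,b_v)=[v=u]-[v=u\mu],
\end{equation}
where a bracket is $1$ if the equation inside it holds and $0$ otherwise. All linking numbers between two lifts of $a$, or between two lifts of $b$, vanish, and so do the lifted framings.

Replace $b$ with parallel copies $b^1,\dots,b^r$, where $b^i$ is oriented as $\epsilon_ib$. The curves $a,b^1,\dots,b^r$ bound disjoint disks in $B$, each of which meets $K$ algebraically zero times. Join each $b^i$ to $a$ by a band in $E_K$, respecting orientations, such that the bands are disjoint and meet the disks only along their attaching arcs. We can arrange that the core of the $i$th band, run from $b^i$ to $a$ and closed up by the basing paths, represents $g_i$. This is because $\pi_1(E_K-\operatorname{int}B)\to G$ is onto. The disks and the bands together form an embedded disk, and we let $\eta$ be its boundary. It is a band sum of curves which are null-homotopic in $E_K$, so it is null-homotopic as well. The whole construction takes place in a neighborhood of a graph, which can be chosen to miss a given knot. This proves (1).

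The lift $\eta_v$ running along $a_v$ is a band sum of $a_v$ and the curves $b^i_{vg_i^{-1}}$. Linking numbers and framings are bilinear under such band sums. By~\eqref{eq:bing}, the $(u,v)$ entry of the linking matrix is therefore
\[
\sum_i\epsilon_i\big([v=ug_i]-[v=u\mu g_i]\big)+\sum_i\epsilon_i\big([u=vg_i]-[u=v\mu g_i]\big)=A_{uv}+A_{vu}.\qedhere
\]
\end{proof}

We return to the covers of Lemma~\ref{lem:tower}. Given $\eta$ as above, let $L_i\subset M_i(K,\chi)$ be its preimage and let $\Lambda_i$ be the linking matrix of $L_i$. A tubular neighborhood of $\eta$ is evenly covered. So we can perform a surgery or an infection simultaneously on $\eta$ and on all its lifts, and obtain branched covers of the modified manifold. The lifts to $Y_i$ give back $Y_i$, since a cover of $Y$ is determined by its restriction to the complement of a ball. We conclude the following.

\begin{lemma}\label{lem:upstairs}
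There is a branching character $\chi'$ for $K(\eta)$ such that $M_i(K(\eta),\chi')$ is obtained from $M_i(K,\chi)$ by surgery on $L_i$ with linking matrix $\Lambda_i-\Id$. The trace of the surgery on $L_2$ is an $N$-fold cover of the trace of the surgery on $L_1$. Likewise, there is a branching character $\chi'$ for $K(\eta;J)$ with $M_i(K(\eta;J),\chi')=M_i(K,\chi)(L_i;J)$. In both cases $\chi'$ agrees with $\chi$ away from the preimage of a ball containing the disk.\qed
\end{lemma}

\begin{corollary}\label{cor:curve}
Let $K$ be a knot in $x$ and let $\epsilon=\pm1$. There is a curve $\eta$ as in Proposition~\ref{prop:curve} such that, for every branching character $\chi$ over $Y_1$, we have $\Lambda_1=0$, while $\Lambda_2$ has a diagonal entry equal to $2\epsilon$.
\end{corollary}

\begin{proof}
Let $E_1\subset Y_1$ be the preimage of $E_K$, and let $G_0$ be the kernel of $\pi_1(E_1)\to H_1(E_1;\F_p)$. It is characteristic in $\pi_1(E_1)$, and hence normal in $G$. It is generated by commutators and $p$th powers, so it maps onto the kernel of $\pi_1(Y_1)\to H_1(Y_1;\F_p)$. Choose $h\in G_0$ mapping to $h_0$, and apply Proposition~\ref{prop:curve} with $\alpha=\epsilon(1-h)$.

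Let $\Omega_i$ be the fiber of $M_i(K,\chi)\to Y$. Since $G_0$ is normal in $G$ and contained in $\ker\chi$, the element $h$ acts trivially on $\Omega_1$. Thus $\Lambda_1=0$. On the other hand, $h$ has no fixed point in $\Omega_2$, because $h_0$ has none in the fiber of the regular cover $Y_2\to Y$.

Since $\chi$ is nonzero on a meridian, there is some $u\in\Omega_1$ with $u\mu\neq u$. Let $v\in\Omega_2$ lie over $u$, and consider
\[
v(1-\mu)(1-h)=v-vh-v\mu+v\mu h.
\]
We have $vh\neq v$, and the last two points lie over $u\mu\neq u$. So the coefficient of $v$ is $1$, and the corresponding diagonal entry of $\Lambda_2$ is $2\epsilon$.
\end{proof}

\section{Topological almost concordance}\label{sec:top}

We recall the signature defect of an $N$-fold cover $M_2\to M_1$ of closed, oriented $3$-manifolds. The group $\Omega_3$ of the classifying space of a finite group is finite. So for some $r\geq1$, the union of $r$ copies of $M_2\to M_1$ bounds an $N$-fold cover $W_2\to W_1$ of compact, oriented, possibly disconnected $4$-manifolds. Set
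\[
\rho(M_2\to M_1)=\tfrac1r\big(\sigma(W_2)-N\sigma(W_1)\big).
\]
The signature is multiplicative under finite covers of closed, oriented topological manifolds~\cite{Scha}. Together with Novikov additivity, this shows that $\rho$ is well defined, and that
\begin{equation}\label{eq:rho}
\rho(M_2'\to M_1')-\rho(M_2\to M_1)=\sigma(W_2)-N\sigma(W_1)
\end{equation}
for any topological cobordism of covers $W_2\to W_1$ from $M_2\to M_1$ to $M_2'\to M_1'$.

With the data of Lemma~\ref{lem:tower} fixed, define for each knot $K$ in $x$
\[
\rho(K)=\max_\chi\ \rho\big(M_2(K,\chi)\to M_1(K,\chi)\big),
\]
where $\chi$ ranges over the finite, nonempty set of branching characters over $Y_1$.

\begin{proposition}\label{prop:rho}
The number $\rho(K)$ is an invariant of topological almost concordance.
\end{proposition}

\begin{proof}
Invariance under concordance follows from Lemma~\ref{lem:concordance} and~\eqref{eq:rho}, since rational homology cobordisms have signature zero. For local knots, we use Lemma~\ref{lem:local}. Choose a compact, oriented $4$-manifold $V$ bounded by $\Sigma_p(J)$. Form the boundary connected sum of $M_1(K,\chi)\times I$ with $m$ copies of $V$, and that of $M_2(K,\chi)\times I$ with $mN$ copies. This is a cobordism of covers for which the right hand side of~\eqref{eq:rho} vanishes.
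\end{proof}

\begin{proof}[Proof of Theorem~A]
By Proposition~\ref{prop:rho}, it suffices to find, for each knot $K$ in $x$, a homotopic knot with a strictly larger value of $\rho$. Let $\chi$ attain the maximum for $K$, and take $\eta$ from Corollary~\ref{cor:curve} with $\epsilon=1$. Let $W_2\to W_1$ be the traces from Lemma~\ref{lem:upstairs}, and let $k$ be the number of components of $L_1$.

The $2$-handles are attached along null-homologous curves, so $\sigma(W_i)=\sign(\Lambda_i-\Id)$. Since $\Lambda_1=0$, we have $\sigma(W_1)=-k$. The matrix $\Lambda_2-\Id$ has size $Nk$ and a positive diagonal entry. So it is not negative definite, and $\sigma(W_2)>-Nk$. By~\eqref{eq:rho},
\[
\rho(K(\eta))\geq\rho(K)+\sigma(W_2)-N\sigma(W_1)>\rho(K).\qedhere
\]
\end{proof}

\section{Smooth almost concordance}\label{sec:smooth}

Our branched covers may have positive first Betti number, so we use the twisted correction term $\underline d$ of Behrens--Golla~\cite{BG}, with coefficients in $\F_2$. It is defined for every closed, connected, oriented $3$-manifold $M$ with a torsion spin$^c$ structure $\ft$. For rational homology spheres it is the $d$-invariant of~\cite{OS}. Write $\delta(M,\ft)=4\underline d(M,\ft)+2b_1(M)$.

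\begin{theorem}[{\cite[Proposition 3.7 and Theorem 4.1]{BG}}]\label{thm:BG}
The invariant $\delta$ is additive under connected sum. Let $(W,\fs)$ be a smooth spin$^c$ cobordism from $(M,\ft)$ to $(M',\ft')$, where $\ft$ and $\ft'$ are torsion. If $W$ is negative semidefinite and $H_1(M;\Q)\to H_1(W;\Q)$ is injective, then
\[
c_1^2(\fs)+b_2^-(W)\leq\delta(M',\ft')-\delta(M,\ft).
\]
In particular, $\delta$ is invariant under smooth spin$^c$ rational homology cobordism.
\end{theorem}

We will only need coarse estimates. Let $\delta^+(M)$ and $\delta^-(M)$ be the maximum and the minimum of $\delta(M,\ft)$ over the finitely many torsion spin$^c$ structures. Both are additive. Let $C_g$ be the value of $\delta^+$ on the product of a circle and a closed orientable surface of genus $g$. The device below of deleting a surface from a cobordism goes back to~\cite{OS}.

\begin{lemma}\label{lem:surgery}
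Let $k\subset M$ be a knot with a Seifert surface of genus $g$, and let $M_n$ be the result of $n$-surgery on $k$.
\begin{enumerate}
\item If $n<0$, then $\delta^+(M)\leq\delta^+(M_n)$.
\item For either sign, $0\leq\delta^\pm(M_0)-\delta^\pm(M)\leq C_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the trace of the surgery, with $n\leq0$, and let $F\subset\operatorname{int}W$ be the capped off Seifert surface. Then $H_1(M)\cong H_1(W)$ and $H_2(W)=H_2(M)\oplus\Z[F]$, with intersection form $0\oplus(n)$. A torsion spin$^c$ structure $\ft$ on $M$ extends to some $\fs$ with $\langle c_1(\fs),F\rangle\in\{0,1\}$. The restriction $\ft'$ to $M_n$ is torsion, and $c_1^2(\fs)+b_2^-(W)\geq0$. So $\delta(M,\ft)\leq\delta(M_n,\ft')$ by Theorem~\ref{thm:BG}. This proves (1).

Now let $n=0$. In this case the extension $\fs$ above is torsion. Conversely, every torsion spin$^c$ structure on $M_0$ extends over the $2$-handle cobordism $W$, and the extension is torsion because $H_2(M_0)\to H_2(W)$ is onto. It therefore suffices to show that $0\leq\delta(M_0,\fs)-\delta(M,\fs)\leq C_g$ for every torsion $\fs$ on $W$. We have seen the first inequality.

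For the second, reverse the orientation of $W$, and delete a neighborhood of $F$ and of an arc from $F$ to $M$. This gives a cobordism $W'$ from $M_0$ to $M\#(F\times S^1)$ with zero intersection form. The kernel of $H_1(M_0;\Q)\to H_1(W;\Q)$ is spanned by the meridian of $k$, which bounds the cocore of the $2$-handle. The cocore meets $F$ once. If a nonzero multiple of the meridian bounded in $W'$, we would obtain a closed class in $W$ pairing nontrivially with $F$, which is impossible. So $H_1(M_0;\Q)\to H_1(W';\Q)$ is injective, and Theorem~\ref{thm:BG} gives $\delta(M_0,\fs)\leq\delta(M,\fs)+C_g$.
\end{proof}

Let $D$ be the positively clasped, untwisted Whitehead double of the right-handed trefoil. It is topologically slice, since its Alexander polynomial is one~\cite{FQ}. It is unknotted by changing one positive crossing in its clasp. By~\cite[Proposition 6.1 and Theorem B.1]{HKL}, the knot Floer complexes of $nD$ and $T_{2,2n+1}$ agree up to acyclic summands, and hence
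\begin{equation}\label{eq:D}
d(S^3_1(nD))=d(S^3_1(T_{2,2n+1}))=-2\lceil n/2\rceil.
\end{equation}

\begin{proposition}\label{prop:infection}
Let $L\subset M$ be a framed link with null-homologous components and linking matrix $\Lambda$.
\begin{enumerate}
\item If $\Lambda=0$, then $\delta^\pm(M(L;J))$ is bounded independently of $J$.
\item If $\Lambda$ has a diagonal entry $f\leq-2$, then $\delta^+(M(L;nD))\to-\infty$ as $n\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\Lambda=0$. After adding tubes, each component $c$ bounds a surface which misses the other components and induces the given framing. Let $g$ be its genus. The surface survives in any manifold $M'$ obtained by infecting along some of the other components. In $M'(c;J)$, the framing longitude of $c$ lies on the gluing torus and still bounds this surface, so the torus framing is its zero framing. This longitude is glued to $\mu_J$. By Lemma~\ref{lem:torus}, zero surgery on it gives the connected sum of $S^3$ with the zero surgery on $c\subset M'$.

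Thus $M'$ and $M'(c;J)$ contain knots with Seifert surfaces of genus $g$ and the same zero surgery. By Lemma~\ref{lem:surgery}(2), their values of $\delta^\pm$ differ by at most $C_g$. Infecting along one component at a time proves (1).

For (2), let $J=nD$ and let $c$ be a component with framing $f$. Changing a positive crossing of a knot to a negative one is effected by $(-1)$-surgery on a crossing circle which is null-homologous in the knot exterior, and it preserves the meridian and the longitude. So a sequence of such surgeries undoes the infections along all components other than $c$. By Lemma~\ref{lem:surgery}(1),
\[
\delta^+(M(L;J))\leq\delta^+(M(c;J)).
\]

Let $\lambda_c$ be the Seifert longitude of $c$. On the gluing torus in $M(c;J)$, consider the curve
\[
\beta=\lambda_c+(f+1)\mu_c=\mu_J+\lambda_J.
\]
Since $\lambda_c$ bounds on one side of the torus and $\mu_c=\lambda_J$ bounds on the other, $\beta$ is null-homologous. For the same reason, its torus framing can be computed in a collar of the torus, and so does not depend on $J$. Taking $J$ to be the unknot shows that this framing is $f+1<0$. By Lemma~\ref{lem:torus}, the corresponding surgery gives $M_{f+1}\#S^3_1(J)$, where $M_{f+1}$ is the $(f+1)$-surgery on $c\subset M$. Lemma~\ref{lem:surgery}(1) and~\eqref{eq:D} now give
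\[
\delta^+(M(c;nD))\leq\delta^+(M_{f+1})-8\lceil n/2\rceil.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~A$'$]
Fix the data of Lemma~\ref{lem:tower}. Using the preferred spin structures, define
\[
\delta(K)=\min_\chi\big(\delta(M_2(K,\chi))-N\delta(M_1(K,\chi))\big).
\]
This is invariant under smooth concordance by Lemma~\ref{lem:concordance} and Theorem~\ref{thm:BG}. It is unchanged by local knotting, by Lemma~\ref{lem:local} and additivity. So it is an invariant of smooth almost concordance.

Let $K$ be any knot in $x$. Choose a branching character $\chi$, and take $\eta$ from Corollary~\ref{cor:curve} with $\epsilon=-1$. The knots $K_n=K(\eta;nD)$ are topologically concordant to $K$. By Lemma~\ref{lem:upstairs},
\[
\delta(K_n)\leq\delta^+\big(M_2(K,\chi)(L_2;nD)\big)-N\delta^-\big(M_1(K,\chi)(L_1;nD)\big).
\]
By Proposition~\ref{prop:infection}, the first term tends to $-\infty$ and the second is bounded. Hence $\delta(K_n)$ takes infinitely many values.
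\end{proof}

\section{Nonslice knots in $S^1\times S^2$}\label{sec:slice}

In this section we prove Theorems~B and~B$'$. Reversing a knot changes the sign of its winding number, so we assume that $w\geq3$ is odd. Let $p$ be a prime factor of $w$. We view $S^2$ as $\CC\cup\{\infty\}$, and put $Z=D^2\times S^2$ and $H=S^1\times\{\infty\}$. All knots, and all balls in which we modify them, are taken disjoint from $H$.

If $K$ has winding number $w$, then $H_1(E_K)=\Z[H]\oplus(\Z/w)[\mu]$. For $j\in\Z/p$, let $\chi_j$ be the branching character over $S^1\times S^2$ itself with $\chi_j(\mu)=1$ and $\chi_j(H)=j$. Let $M(K,j)$ be the corresponding branched cover.

Let $F\subset Z$ be a connected, oriented, locally flat surface bounded by $K$, and let $\lambda(F)$ be its intersection number with $D^2\times\{\infty\}$. Every integer occurs as $\lambda(F)$, since we may add copies of $\pm\{pt\}\times S^2$ and resolve the intersections. The group $H_1(Z-F)\cong\Z/w$ is generated by $\mu$, and in it $[H]=\lambda(F)[\mu]$. So there is a $p$-fold cyclic cover $X_F\to Z$ branched along $F$, with $\partial X_F=M(K,\lambda(F))$.

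We use the following case of the $G$-signature theorem, which is valid in the locally flat setting~\cite[Section 14B]{Wal}. If $\widetilde V$ is a $p$-fold cyclic cover of a closed, oriented $4$-manifold $V$, branched along a connected, oriented surface $\Sigma$, then
\begin{equation}\label{eq:Gsign}
\sigma(\widetilde V)=p\,\sigma(V)-\frac{p^2-1}{3p}\,\Sigma\cdot\Sigma.
\end{equation}

\begin{lemma}\label{lem:fillings}
Let $K$ have winding number $w$.
\begin{enumerate}
\item If $F$ and $F'$ are bounded by $K$ and $\lambda(F)\equiv\lambda(F')\pmod p$, then
\[
\sigma(X_F)-\sigma(X_{F'})=-\frac{2w(p^2-1)}{3p}\big(\lambda(F)-\lambda(F')\big).
\]
\item If $\Delta$ is a disk bounded by $K$, then $b_2^+(X_\Delta)+b_2^-(X_\Delta)\leq p-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $Z\cup-Z=S^2\times S^2$, the surface $F\cup-F'$ has intersection numbers $w$ and $\lambda(F)-\lambda(F')$ with the two factors. So its square is $2w(\lambda(F)-\lambda(F'))$, and (1) follows from~\eqref{eq:Gsign}.

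For (2), let $\Pi=\pi_1(Z-\Delta)$ and let $\Pi_0$ be the kernel of $\Pi\to\Z/p$. A finite $p$-group with cyclic abelianization is cyclic, so every finite $p$-group quotient of $\Pi$ has order at most $w$. If $b_1(\Pi_0)$ were positive, the quotients $\Pi/[\Pi_0,\Pi_0]\Pi_0^{p^k}$ would be arbitrarily large finite $p$-groups. Thus $b_1(X_\Delta)=0$, and $b_3(X_\Delta)=0$ by duality. The Euler characteristic of $X_\Delta$ is $2p-(p-1)$, so $b_2(X_\Delta)=p$. The preimage of a sphere $\{pt\}\times S^2\subset\partial Z$ is nonzero in $H_2(X_\Delta;\Q)$, since it pushes forward to $p[S^2]$. It lies in the boundary, so it is in the radical of the intersection form.
\end{proof}

\subsection{Winding number three}

\begin{proof}[Proof of Theorem~B]
Let $w=p=3$. By Lemma~\ref{lem:fillings}(1), the residue
\[
s(K,j)=\sigma(X_F)\in\Z/16,\qquad\text{where }\lambda(F)\equiv j\pmod3,
\]
does not depend on $F$. By Lemma~\ref{lem:fillings}(2), a topologically slice knot has $s(K,j)\in\{0,\pm1,\pm2\}$ for some $j$.

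Let $\eta$ be a curve from Proposition~\ref{prop:curve}, and let $\Lambda^j$ be the linking matrix of its lifts to $M(K,j)$. We claim that
\begin{equation}\label{eq:s}
s(K(\eta),j)=s(K,j)+\sign(\Lambda^j-\Id)+3.
\end{equation}
Choose surfaces $F$ and $F'$ for $K$ and $K(\eta)$ with $\lambda(F)=\lambda(F')\equiv j$. Let $W$ be the trace of $(-1)$-surgery on $\eta$, and consider the surface $F\cup(K\times I)\cup-F'$ in
\[
Z\cup W\cup-Z=(S^2\times S^2)\#\overline{\mathbb{CP}}{}^2.
\]
It has intersection number zero with the exceptional sphere, by Proposition~\ref{prop:curve}(1), and with the factor $S^2\times\{\infty\}$. So its square is zero. By~\eqref{eq:Gsign}, the branched cover has signature $-3$. By additivity, this signature equals $\sigma(X_F)+\sign(\Lambda^j-\Id)-\sigma(X_{F'})$, which proves the claim.

Now fix $j$, choose $h\in\pi_1(E_K)$ homologous to $H-j\mu$, and take $\alpha=1+h+h^2$. For $j'\neq j$, the element $h$ permutes the three points of the fiber of $M(K,j')$ cyclically, and so $\Lambda^{j'}=0$. It acts trivially on the fiber of $M(K,j)$. So $\Lambda^j$ is the matrix of $3(2-\mu-\mu^{-1})$, with eigenvalues $0,9,9$. By~\eqref{eq:s}, twisting along $\eta$ adds $4$ to $s(K,j)$ and leaves the other two values unchanged. Repeating this, we obtain a knot $K$ with $s(K,j)\in\{4,5,6,7\}$ for all $j$. This knot is not topologically slice.

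Finally, the conclusion of Lemma~\ref{lem:tower} holds with $p=3$, $Y_1=S^1\times S^2$, and $Y_2$ the double cover. The curves used in the proof of Theorem~A have $\Lambda^j=0$ for all $j$, by Corollary~\ref{cor:curve}. So twisting along them increases $\rho$ without changing any $s(K,j)$. This produces the required infinite family.
\end{proof}

\subsection{Topologically slice knots}
Consider the disk $\Delta_0=\{(z,y)\in Z\mid y^w=z\}$. Its boundary $K_0$ is the $(w,1)$-cable of $S^1\times\{0\}$. We first show that the slice disks for $K_0$ are very constrained.

\begin{lemma}\label{lem:disks}
Let $\Delta\subset Z$ be a locally flat disk bounded by $K_0$. Then either $\lambda(\Delta)=0$ and $X_\Delta$ is negative semidefinite, or $\lambda(\Delta)=-1$ and $X_\Delta$ is positive semidefinite.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(\Delta)$. We begin by showing that $|\lambda|\leq1$. Suppose that $p$ divides $\lambda$, and note that $\lambda(\Delta_0)=0$. By Lemma~\ref{lem:fillings}(2), the signatures of $X_\Delta$ and $X_{\Delta_0}$ differ by at most $2(p-1)$. If $\lambda\neq0$, then by Lemma~\ref{lem:fillings}(1) they differ by at least $2(p^2-1)$. So $\lambda=0$.

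Suppose that $p$ does not divide $\lambda$. We use the Casson--Gordon obstruction developed in~\cite[Section 6]{DNPR} from~\cite{GL}. The boundary $M$ of the exterior of $\Delta$ is surgery on a link $L\subset S^3$, which consists of $K_0$ and the $0$-framed unknot describing $S^1\times S^2$. The linking number is $w$, the meridians are $\mu$ and $H$, and the framing $f$ of $K_0$ satisfies $|f|=2w|\lambda|$ by~\cite[Proposition 6.2]{DNPR}. By~\cite[Corollary 6.5]{DNPR}, a character $\psi\colon H_1(M)\to\CC^\times$ of order $p$ which extends over the disk exterior has Casson--Gordon invariant $|\sigma(M,\psi)|\leq1$.

Take such a character with $\psi(\mu)=e^{2\pi ir}$, where $r=\frac{p-1}{2p}$. Then $\psi(H)=\psi(\mu)^\lambda=e^{2\pi it}$ with $0<t<1$. Both values are primitive $p$th roots of unity, so the surgery formula of~\cite[Theorem 6.7]{CF} applies. It reads
\[
\sigma(M,\psi)=\sigma_L(e^{2\pi ir},e^{2\pi it})-w(1-2r)(1-2t)+2r(1-r)f,
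\]
where $\sigma_L$ is the multivariable signature. The link $L$ is the $(2,2w)$ torus link, which bounds two disks meeting in $w$ clasps. So $\sigma_L$ is the signature of a matrix of size $w-1$. We also have $|1-2r|\leq\frac13$ and $2r(1-r)\geq\frac49$. If $|\lambda|\geq2$, then
\[
|\sigma(M,\psi)|\geq\frac{16w}{9}-(w-1)-\frac w3>1,
\]
a contradiction. Thus $|\lambda|\leq1$ in all cases.

The involution $\iota(z,y)=(z,1/\overline y)$ reverses the orientation of $Z$ and fixes $K_0$ pointwise. The projection of $K_0$ to $S^2$ runs once around the equator, so $\Delta$ has intersection number $\lambda+1$ with $D^2\times\{0\}$. Hence $\lambda(\iota\Delta)=-\lambda-1$. Applying our bound to $\iota\Delta$ shows that $\lambda\in\{0,-1\}$. Since $X_{\iota\Delta}=-X_\Delta$, it remains only to treat the case $\lambda=0$.

The manifold $X_{\Delta_0}$ is a complex surface, given away from $y=\infty$ by $v^p=y^w-z$. The preimage of $\{0\}\times S^2$ consists of $p$ spheres $R_k$, given by $v=e^{2\pi ik/p}y^{w/p}$. They pass through a common point, so $R_k\cdot R_l>0$ for $k\neq l$. Their sum is homologous to the preimage of a nearby fiber, so $R_k\cdot\sum_lR_l=0$. Consequently
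\[
\Big(\sum_ka_kR_k\Big)^2=-\sum_{k<l}(a_k-a_l)^2\,R_k\cdot R_l,
\]
and $b_2^-(X_{\Delta_0})\geq p-1$. By Lemma~\ref{lem:fillings}(2), $\sigma(X_{\Delta_0})=-(p-1)$. If $\lambda=0$, then $X_\Delta$ has the same signature by Lemma~\ref{lem:fillings}(1), and so $b_2^+(X_\Delta)=0$ by Lemma~\ref{lem:fillings}(2).
\end{proof}

\begin{proof}[Proof of Theorem~B$'$]
Let $h\in\pi_1(E_{K_0})$ be represented by $H$, and apply Proposition~\ref{prop:curve} to $K_0$ with $\alpha=-(1+h+\dots+h^{p-1})$. The lifts of the resulting curve $\eta$ have zero linking matrix in $M(K_0,-1)$, where $h$ permutes the fiber cyclically. They have framings $-2p$ in $M(K_0,0)$, where $h$ acts trivially. Put $K_n'=K_0(\eta;nD)$. By Lemma~\ref{lem:upstairs} and Proposition~\ref{prop:infection}, there is a constant $C$ such that
\[
\delta^+(-M(K_n',-1))\leq C\ \text{ for all }n,\qquad\text{and}\qquad\delta^+(M(K_n',0))\to-\infty.
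\]
For the first assertion, note that $-M(K_n',-1)$ is an infection of $-M(K_0,-1)$ by the mirror image of $nD$.

Next choose a topologically slice knot $J\subset S^3$ with $\delta^+(-\Sigma_p(J))<-C$. To find one, apply Proposition~\ref{prop:curve} to the unknot $U\subset S^3$ with $\alpha=-1$. The resulting curve $\eta'$ lifts to curves of framing $-2$ in $\Sigma_p(U)$. By Proposition~\ref{prop:infection}(2), the mirror image of $U(\eta';mD)$ will do for large $m$.

Let $K_n=K_n'\#J$, so that $M(K_n,j)=M(K_n',j)\#\Sigma_p(J)$. For all large $n$ we have
\begin{equation}\label{eq:negative}
\delta^+(M(K_n,0))<0\qquad\text{and}\qquad\delta^+(-M(K_n,-1))<0.
\end{equation}
Each $K_n$ is topologically concordant to $K_0$ by an annulus disjoint from $H\times I$. In particular, these knots are topologically slice and topologically concordant to each other.

Suppose that $K_n$ bounds a smooth disk $\Delta$. Adding the concordance gives a locally flat disk $\Delta'$ for $K_0$, with $\lambda(\Delta')=\lambda(\Delta)$. As in Lemma~\ref{lem:concordance}, $X_{\Delta'}$ is the union of $X_\Delta$ and a rational homology cobordism, so the two have the same rational intersection form. By Lemma~\ref{lem:disks}, one of $M(K_n,0)$ and $-M(K_n,-1)$ bounds the smooth, negative semidefinite spin manifold $\pm X_\Delta$. Remove a ball from it and apply Theorem~\ref{thm:BG} to the resulting cobordism from $S^3$. This shows that the boundary has $\delta^+\geq0$, contradicting~\eqref{eq:negative}. So $K_n$ is not smoothly slice for large $n$.

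Finally, with the preferred spin structures, $\min_j\delta(M(K,j))$ is an invariant of smooth concordance, by Lemma~\ref{lem:concordance}. Its value on $K_n$ tends to $-\infty$, so infinitely many of the $K_n$ are pairwise distinct in smooth concordance.
\end{proof}

\end{document}
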